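# Categoricity spectra of accessible categories and infinite-quantifier logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Morley's categoricity theorem has no analogue for infinite-quantifier logic. If κ is strongly compact, there is a κ-accessible category with amalgamation which, from κ on, is categorical in internal size ℵ_α exactly when α is even. There is also a complete L_{κκ}-theory with this behaviour at all suitably closed cardinals. Under the same hypothesis we solve the spectrum problem: at suitably closed cardinals, the categoricity spectra of accessible categories, and of L_{∞∞}-sentences, are exactly the Π¹₂ classes. A separate example refutes, in ZFC, both eventual categoricity and the Löwenheim–Skolem property for internal sizes.

## 1. Introduction

### Previous results

Eventual categoricity asserts that a class with a unique model in one sufficiently large cardinal has a unique model in all sufficiently large cardinals. For finite quantifiers the results are positive:

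- Makkai and Shelah [MS] proved it for L_{κω}, with κ strongly compact, starting from a successor cardinal.
- Shelah and Vasey [SV] proved it for abstract elementary classes (AECs), assuming a proper class of strongly compact cardinals.
- A 2026 preprint [O] proves it for all AECs in ZFC.

Espíndola [E1] extended Deligne's completeness theorem to κ-geometric logic, which has infinite quantifiers. Building on this, he announced eventual categoricity for accessible categories with all directed colimits, under the singular cardinal hypothesis (SCH) [E2]. The problem for arbitrary κ-geometric theories, equivalently for arbitrary accessible categories, remained open.

The known irregularities come from countable cofinality. If V=L, a sentence of Shelah [Sh] is categorical in the large cardinals of cofinality ω and in no other large cardinals. Hilbert spaces of different dimensions can have the same cardinality. Both irregularities disappear when cardinality is replaced by internal size [LRV1]. This left three problems.

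1. Does every large accessible category have objects of all sufficiently large internal sizes? (Beke and Rosický [BR]. Under SCH it has objects of all sizes of sufficiently large cofinality [LRV2].)
2. Does eventual categoricity hold in internal size for accessible categories whose morphisms are monic, that is, for μ-AECs? ([BGLRV, §6], [LRV1, Question 1.2].)
3. What are the categoricity spectra of L_{κκ}-theories, for κ strongly compact? (Shelah [Sh, §0].)

### Definitions

An object has *size* λ if λ⁺ is the least regular cardinal ρ for which it is ρ-presentable. We write I(λ,𝒦) for the number of isomorphism types of objects of size λ in 𝒦. We write I(λ,T) for the number of isomorphism types of models of T of cardinality λ. In either case the *categoricity spectrum* is the class of λ for which this number is 1.

For uncountable regular θ, an infinite cardinal λ is *θ-good* if λ^{<θ}=λ and ν^{<θ}<λ for all ν<λ. For example, if ξ≥θ, then (2^ξ)^{+n} is θ-good for every n≥1. A θ-good cardinal exceeds 2^{<θ} and is θ′-good for all smaller θ′. Two classes of cardinals *agree on good cardinals* if, for some θ, they contain the same θ-good cardinals. Restricting to good cardinals also removes the two irregularities above.

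Let τ⊆τ′ be vocabularies and Φ a sentence of L_{∞ω}(τ′). Call a τ-structure an *obstruction* if it has no expansion satisfying Φ. The *Π¹₂ class* defined by these data is

S = {λ : there is no obstruction of cardinality λ}.

We say S is *defined below κ* if Φ∈L_{κω} and |τ′|<κ.

For an uncountable regular cardinal κ, let **(H_κ)** say that at least one of the following holds:

- every κ-complete filter extends to a countably complete ultrafilter;
- κ≥ℵ₂ and the P-ideal dichotomy (PID) holds.

The first alternative holds if some cardinal ≤κ is strongly compact. PID follows from the Proper Forcing Axiom [T]. Clearly (H_κ) passes to larger regular cardinals.

### New results

**Theorem A (ZFC).** There is an accessible category, with all morphisms monic, that has an object of infinite size λ if and only if λ^{ℵ₀}=λ. There is another that is categorical in infinite size λ if and only if λ^{ℵ₀}>λ.

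This answers Problems 1 and 2 negatively. It still exploits countable cofinality. The main theorem shows that no restriction to large cofinalities, successors or good cardinals repairs the conjecture.

**Theorem B.** Assume (H_κ), and let S be a Π¹₂ class defined below κ.

1. There is a κ-accessible category 𝒦 such that, for every λ≥κ,

   I(λ,𝒦)=1 if λ∈S, and I(λ,𝒦)=2^λ if λ∉S.

   All its morphisms are monic, and it has amalgamation, joint embedding and no maximal objects.
2. 𝒦 is equivalent to the category of models of a κ-geometric theory T with I(λ,T)=I(λ,𝒦) for all κ-good λ. If κ^{<κ}=κ, then T has at most κ axioms.
3. If κ is strongly compact, there is a theory T′⊆L_{κκ}, in a vocabulary of size <κ, with I(λ,T′)=I(λ,𝒦) for all κ-good λ.

**Corollary C.** If κ is strongly compact, there is a complete L_{κκ}-theory which, for every κ-good ℵ_α, has one model of cardinality ℵ_α if α is even and 2^{ℵ_α} models if α is odd.

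Thus the hypothesis that gives Morley's theorem for L_{κω} refutes it for L_{κκ}.

**Theorem D.** Assume (H_κ) for some κ. For a class S of cardinals, the following are equivalent.

1. S agrees on good cardinals with a Π¹₂ class.
2. S agrees on good cardinals with the categoricity spectrum of an accessible category.
3. S agrees on good cardinals with the categoricity spectrum of an L_{∞∞}-sentence.

The implications (2)⇒(3)⇒(1) hold in ZFC. We do not know whether (1)⇒(2) does. We make no claim about categories with all directed colimits, which are the subject of [E2].

### Method and conventions

Silver observed that classes of *reducts* can have irregular categoricity spectra (see [K]). Such classes are usually not accessible. Instead of forgetting witnesses, we freely adjoin an isomorphism for each witness, from the structure it expands to a bare set. Morphisms then have normal forms and lengths, as in Bass–Serre theory. The key step, Proposition 5.2, replaces a directed diagram of bounded length by a diagram of ordinary embeddings. Hypothesis (H_κ) supplies the bound.

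Vocabularies are finitary and may contain nullary symbols. One-sorted structures are nonempty. We write ‖a‖ for the cardinality of a, and a⊆b for "a is a substructure of b". We use basic facts about accessible categories from [AR, MP]. We also use the downward Löwenheim–Skolem theorem [D]: for θ regular and λ=λ^{<θ}, an L_{θθ}-theory in at most λ symbols that has a model of cardinality ≥λ has one of cardinality λ.

## 2. Proof of Theorem A

Consider algebras A with unary operations π_n (n<ω) such that every fibre of the map

π : A → A^ω, x ↦ (π_n x)_{n<ω},

is infinite. Let 𝒦₀ be the category of these algebras and their embeddings. There is such an algebra of cardinality λ exactly when λ is infinite and λ^{ℵ₀}=λ.

The class is closed under ℵ₁-directed unions, so each A is ‖A‖⁺-presentable. Every subset of A of cardinality at most 2^{ℵ₀} lies in a 𝒦₀-subalgebra of cardinality 2^{ℵ₀}. To see this, close under the operations and add countably many preimages of each sequence, in ω₁ steps. Hence 𝒦₀ is (2^{ℵ₀})⁺-accessible.

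Let ρ≤‖A‖ be regular and uncountable. Choose elements r_α (α<ρ) in distinct fibres of π. For β<ρ, let A_β be the set of x such that the subalgebra generated by x contains no r_α with α≥β. Each A_β is closed under the operations and omits r_β. The sets A_β increase, and their union is A because each element generates a countable subalgebra.

A sequence from A_β has infinitely many preimages in A. At most one of them is an r_α, and all the others lie in A_β. So every nonempty A_β belongs to 𝒦₀. Thus A is a ρ-directed union of proper subobjects, and is not ρ-presentable. It follows that A has size exactly ‖A‖. This proves the first assertion.

For the second, take the disjoint union of 𝒦₀ with the category of sets and injections. The latter has exactly one object of each infinite size. ∎

## 3. A boundedness lemma

The ultrafilter argument below resembles one of Paré and Rosický [PR]. The PID argument adapts Todorčević's refutation of square principles [T]. See [LH] for related results.

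An ideal ℐ of countable subsets of a set I, containing the finite sets, is a *P-ideal* if any countably many members are contained, modulo finite sets, in a single member. PID says that every such ideal satisfies one of the following:

- some uncountable subset of I has all its countable subsets in ℐ;
- I is a countable union of sets, none of which has an infinite subset in ℐ.

**Lemma 3.1.** Assume (H_κ). Let I be κ-directed, and let c(i,j)∈ω, for i≤j, satisfy

|c(i,k)−c(i,j)| ≤ c(j,k) whenever i≤j≤k.

Then c is bounded on the pairs from some cofinal subset of I.

*Proof.* We use repeatedly that if an ℵ₁-directed set is a countable union of subsets, then one of them is cofinal.

Assume the first alternative of (H_κ). The tails of I generate a κ-complete filter. Extend it to a countably complete ultrafilter U. For each i, the function c(i,·) has a constant value d(i) on a set in U. Choose a cofinal set J on which d has a constant value n. For i≤j in J there is k≥j with c(i,k)=c(j,k)=n. Hence c(i,j)≤2n.

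Now assume PID and κ≥ℵ₂. Let ℐ consist of the countable X⊆I on which c(·,k) is finite-to-one, where k is an upper bound of X. This does not depend on k: comparing two upper bounds with a common upper bound shows that the corresponding functions differ by a bounded amount. So ℐ is an ideal containing the finite sets. It is a P-ideal. Indeed, given X_n∈ℐ with a common upper bound k, the set

⋃_n {i∈X_n : c(i,k)≥n}

belongs to ℐ and almost contains every X_n.

The first alternative of PID is impossible. A set of cardinality ℵ₁ has an upper bound k, and c(·,k) is constant on an infinite subset of it.

Hence some cofinal A⊆I has no infinite subset in ℐ. For each k, the function c(·,k) is then bounded on {i∈A : i≤k}, say by b(k). Otherwise a sequence along which it strictly increases would belong to ℐ. Take a cofinal subset of A on which b is constant. ∎

## 4. Adjoining isomorphisms freely

A *universal class* is a class of structures closed under isomorphisms, substructures and directed unions. Fix universal classes 𝒱 and 𝒲. Assume that the vocabulary σ of 𝒲 contains two disjoint copies of the vocabulary of 𝒱, and that the two corresponding reducts w₀,w₁ of each w∈𝒲 belong to 𝒱.

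An *edge* is a pair e=(w,ε) with w∈𝒲 and ε∈{0,1}. Its source, target and reverse are

s(e)=w_ε, t(e)=w_{1−ε}, ē=(w,1−ε).

Universes, subedges, generation, embeddings and unions of edges refer to the structure w, with ε fixed.

Let 𝒦 be the category with the same objects as 𝒱, generated by the embeddings of 𝒱 and an arrow [e] : s(e)→t(e) for each edge. The relations say that embeddings compose as in 𝒱, with the same identities, and that

**(R1)** [ē][e]=1;

**(R2)** [e′]f=f[e] for every embedding of edges f : e→e′.

In (R2), f also denotes the induced embeddings of sources and of targets. Every morphism has an underlying injection of universes, with [e] acting as the identity.

A *path* from a to b is a sequence p=(u;e₁,…,e_n), with n≥0. Here u is an isomorphism of structures from a onto some a₀, and the e_k are edges. Writing a_k=t(e_k) for k≥1, we require:

- **(P1)** a_{k−1}⊆s(e_k), and the universe of a_{k−1} generates e_k;
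- **(P2)** a_n⊆b;
- **(P3)** e_{k+1}≠ē_k.

All these structures live on subsets of b, so the paths from a to b form a set P(a,b). Any sequence satisfying (P1) and (P2) determines a morphism

⟨p⟩ : a ≅ a₀ ⊆ s(e₁) → a₁ ⊆ s(e₂) → ⋯ → a_n ⊆ b.

**Lemma 4.1.** The map p↦⟨p⟩ is a bijection from P(a,b) onto 𝒦(a,b).

*Proof.* Following van der Waerden's method for free products, we let the generators act on paths.

An embedding f : b→c acts by transporting the whole path along f. An edge e with s(e)=b acts as follows. Let e′ be the subedge of e generated by the universe of a_n.

- If n≥1 and e′=ē_n, delete e_n.
- Otherwise, append e′.

The result is a path to t(e). In the first case (P2) holds because a_{n−1}⊆s(e_n)=t(e′)⊆t(e). In the second it holds because t(e′)⊆t(e).

The action respects composition of embeddings. It respects (R2) because embeddings preserve generated subedges.

We check (R1). If e appends e′, then the subedge of ē generated by the universe of e′ is the reverse of e′, so ē deletes it. If e deletes e_n, then e_n is a subedge of ē. By (P1) it is the one generated by a_{n−1}, and by (P3) ē appends it again.

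So 𝒦 acts on paths. Relations (R1) and (R2) give ⟨ψ·p⟩=ψ⟨p⟩ for each generator ψ, hence for every morphism ψ. Let 1_a be the identity path of length zero. Then ⟨ψ·1_a⟩=ψ. Conversely, (P1) and (P3) give ⟨p⟩·1_a=p. ∎

In particular 𝒦 is locally small. Let ℓ(φ) be the number of edges in the path of φ. The morphisms of length zero are exactly the embeddings.

**Lemma 4.2.**

(a) Every morphism of 𝒦 is monic.

(b) Two objects are isomorphic in 𝒦 if and only if they are connected by a finite sequence of edges and isomorphisms of structures.

(c) |ℓ(ψφ)−ℓ(φ)| ≤ ℓ(ψ).

(d) If ℓ(φ)>0, there is a factorization φ=φ′η such that every ψ composable with φ satisfies

ℓ(ψφ′)=ℓ(ψφ)−1 or ℓ(ψφ)≤ℓ(ψ)−ℓ(φ).

*Proof.* (a) Each generator acts injectively on paths.

(b) Edges give isomorphisms by (R1). Conversely, the underlying injection of an isomorphism is onto, so all inclusions in its path are equalities.

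(c) The morphism ψ is a composite of embeddings and ℓ(ψ) edges. Each embedding preserves the length of a path, and each edge changes it by one.

(d) Let φ have path (u;e₁,…,e_n). Let η : a→a₁ have path (u;e₁), and let φ′ have path (id;e₂,…,e_n). Apply the factors of ψ, one at a time, to the paths of φ and φ′ simultaneously.

As long as the first path has never reached length zero, the second path is obtained from it by omitting its first edge. Indeed, the two paths end in the same structure, so each step treats them alike unless it deletes that first edge.

If the first path never reaches length zero, the first alternative holds. Otherwise at least n of the ℓ(ψ) edge steps are spent reaching length zero. The final length is then at most ℓ(ψ)−n. ∎

## 5. Accessibility

**Lemma 5.1.** Let λ be regular and uncountable, and let b=⋃_{i∈I} b_i be a λ-directed union in 𝒱. Then b is the colimit of the b_i in 𝒦. The functor 𝒦(a,−) preserves this colimit whenever ‖a‖+|σ|<λ.

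*Proof.* Let p=(u;e₁,…,e_n) go from b to c and satisfy (P1) and (P2). For b′⊆b, define the *trace* of p on b′ to be (u↾b′;e′₁,…,e′_n). Here e′₁ is the subedge of e₁ generated by u[b′], and e′_{k+1} is the subedge of e_{k+1} generated by the universe of e′_k. The trace satisfies (P1) and (P2), and by (R2) it represents ⟨p⟩↾b′.

*Existence.* Let φ_i : b_i→c be a cocone, and let p_i be the path of φ_i. By Lemma 4.2(c), ℓ(φ_i) is nondecreasing in i. As I is ℵ₁-directed, it is bounded. So it has a constant value n on a tail.

For i≤j in this tail, compute p_i by letting ⟨p_j⟩ act on the inclusion b_i⊆b_j. All n edge steps must append an edge, so p_i is the trace of p_j. The p_i therefore increase coordinatewise. Their coordinatewise union p satisfies (P1) and (P2) and has trace p_i on b_i. Thus ⟨p⟩ restricts to every φ_i.

*Uniqueness.* Let φ : b→c have path p=(u;e₁,…,e_n), with trace (u^i;e^i₁,…,e^i_n) on b_i. Since the operations are finitary, induction on k gives e_k=⋃_i e^i_k.

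If e^i_{k+1} were the reverse of e^i_k for cofinally many i, then e_{k+1}=ē_k, contrary to (P3). So for all large i the trace satisfies (P3), and is the path of φ↾b_i. Hence the restrictions of φ determine p.

*Preservation.* The last structure of a path from a to b has cardinality at most ‖a‖+|σ|+ℵ₀<λ, so it lies in some b_i. The morphism then factors through b_i, and does so uniquely by Lemma 4.2(a). ∎

Call a directed diagram (D_i,δ_{ij}) in 𝒦 *bounded* if ℓ(δ_{ij}) is bounded on some cofinal set of indices. The next proposition is a theorem of ZFC.

**Proposition 5.2.** Let λ be regular and uncountable. Every bounded λ-directed diagram in 𝒦 has a colimit. The functor 𝒦(a,−) preserves it whenever ‖a‖+|σ|<λ.

*Proof.* Passing to a cofinal set of indices I, assume that ℓ(δ_{ij})≤B for all i≤j.

An *element* with domain a is a member x of colim_k 𝒦(a,D_k). It is represented by compatible morphisms x^k : a→D_k for all large k. Write x≤y if x=yφ for some morphism φ. Such a φ is unique, because the y^k are monic. Let ι_i be the element represented by the identity of D_i. Every element is ≤ι_k for all large k.

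Fix any ultrafilter U on I containing the tails. For an element x, the lengths ℓ(x^k) are bounded on a tail, since ℓ(x^k)≤ℓ(x^i)+B for k≥i. Let d(x) be their value for U-almost all k. Put

m(i)=min{d(x) : x≥ι_i}.

This function is nondecreasing and at most B, so it has a constant value m on a tail I′. For each i∈I′ choose x_i≥ι_i with d(x_i)=m, and let b_i be its domain.

*Claim. If x_i=x_jφ, then φ is an embedding.*

Suppose ℓ(φ)>0, and factor φ=φ′η as in Lemma 4.2(d). The element x′=x_jφ′ satisfies x′≥x_i≥ι_i, so d(x′)≥m. For U-almost all k, the morphism ψ=(x_j)^k therefore satisfies

ℓ(ψ)=m, ℓ(ψφ)=m, ℓ(ψφ′)≥m.

This contradicts both alternatives of Lemma 4.2(d), and proves the claim.

The elements ι_i and x_i (i∈I′), preordered by ≤, index a λ-directed diagram in 𝒦. The original diagram on I′ is cofinal in it. So is the subdiagram on the x_i, because x_i≥ι_i. These diagrams therefore have the same colimits, also after applying any functor.

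By the claim, the subdiagram on the x_i is a λ-directed system of embeddings between the b_i. It is isomorphic to a λ-directed system of inclusions in 𝒱, so Lemma 5.1 applies. ∎

**Theorem 5.3.** Assume (H_κ) and |σ|<κ. Then 𝒦 is κ-accessible. Its κ-presentable objects are those of cardinality <κ. Every object of cardinality λ≥κ has size λ.

*Proof.* By Lemma 4.2(c), Lemma 3.1 applies to c(i,j)=ℓ(δ_{ij}). So every κ-directed diagram is bounded. By Proposition 5.2, 𝒦 has κ-directed colimits, and a is ρ-presentable whenever ρ≥κ is regular and ‖a‖<ρ.

For regular ρ≥κ, each object b is the ρ-directed colimit of its substructures of cardinality <ρ, by Lemma 5.1. Taking ρ=κ proves accessibility. If ρ≤‖b‖, the identity of b factors through none of these substructures, because morphisms have underlying injections. So b is not ρ-presentable. ∎

## 6. Realizing a Π¹₂ class

### Proof of Theorem B(1)

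Let τ and Φ define S. We make three preparations.

First, we may assume that τ is relational. Replace its function symbols by their graphs, and add to Φ a disjunct saying that some graph is not a function.

Second, add to τ a binary relation symbol not occurring in Φ. This leaves S unchanged. For infinite λ∉S there are now at least 2^λ nonisomorphic obstructions of cardinality λ, since there are that many nonisomorphic binary relations.

Third, Skolemize Φ by adding a relation symbol for each subformula and a function symbol for each quantified subformula. This gives a vocabulary τ″ of size <κ and fewer than κ sentences ∀x̄ θ_α(x̄), with θ_α quantifier-free and x̄ finite. A τ-structure expands to a model of Φ exactly when it expands to a model of all these sentences.

Now add a unary predicate Q and function symbols h_α(x̄,y). Let 𝒲 consist of the structures satisfying, for every α and x̄:

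> if θ_α(x̄) fails, then h_α(x̄,·) is an injection of the universe into Q.

This is a universal class.

Let 𝒱 consist of all (τ∪{Q})-structures together with all bare sets, with no embeddings between the two kinds. Formally, a nullary relation symbol distinguishes the kinds, and all other relations of a bare set are empty. For w∈𝒲, let w₀ be its (τ∪{Q})-reduct and w₁ its bare universe. After naming these two structures in the vocabulary of 𝒲, we are in the setting of §4 with |σ|<κ. Let 𝒦 be the resulting category.

*Counting.* A (τ∪{Q})-structure a has the form w₀ exactly when a↾τ is not an obstruction or |Q^a|=‖a‖. Indeed, in a member of 𝒲 either all the Skolem axioms hold or some h_α(x̄,·) injects the universe into Q. Conversely, either condition provides an expansion in 𝒲.

Let λ≥κ. By Theorem 5.3, the objects of size λ are those of cardinality λ. If λ∈S, each of them is isomorphic in 𝒦 to a bare set, so I(λ,𝒦)=1.

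If λ∉S, take 2^λ nonisomorphic obstructions and put Q=∅. No edge meets these structures or their isomorphic copies. By Lemma 4.2(b) they remain nonisomorphic in 𝒦. There are at most 2^λ structures of cardinality λ up to isomorphism, so I(λ,𝒦)=2^λ.

*Amalgamation.* We first prove:

(∗) If w∈𝒲 and w₀⊆c, there is w′∈𝒲 with w⊆w′ and c⊆w′₀.

Extend c by a set Y of ‖c‖+ℵ₀ new points, all in Q. Interpret the remaining symbols of τ″ in any way that extends w. For x̄ in w, the truth value of θ_α(x̄) is unchanged. Define h_α(x̄,·) as follows.

- If x̄ lies in w and θ_α(x̄) holds, extend the old function arbitrarily.
- If x̄ lies in w and θ_α(x̄) fails, extend the old injection by mapping the points outside w injectively into Y.
- If x̄ does not lie in w, take any injection of the new universe into Y.

This proves (∗).

Next we show that, given a morphism φ : a→b and an embedding g : a→c, there are a morphism φ′ : c→d and an embedding g′ : b→d with φ′g=g′φ. By pasting squares we may assume that φ is a generator. We may also assume that g is an inclusion.

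If φ is an embedding, use amalgamation of relational structures. If φ=[(w,0)], use (∗) and (R2), with d=w′₁. If φ=[(w,1)], first put on the bare set c any structure extending w₀. Then use (∗) and (R2), with d=w′₀.

Every morphism is a composite of embeddings and isomorphisms, so pasting these squares amalgamates an arbitrary span.

Finally, adding enough points to Q shows that every object maps to a bare set, and hence to all larger bare sets. This gives joint embedding and the absence of maximal objects. ∎

### Examples

**Lemma 6.1.** The class {ℵ_α : α even} is a Π¹₂ class defined by a first-order sentence. (Zero and limit ordinals are even.)

*Proof.* Let τ consist of a binary relation <, unary predicates C and E, and a binary function g. Write ↓x={y : y<x}. Consider the following first-order conditions.

- The relation < is a linear order.
- If x∉C, then g(x,·) injects ↓x into ↓z for some z<x.
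- E consists of those x∈C which do not have an immediate predecessor in C that belongs to E.
- C has a largest element, and this element belongs to E.

Let Φ say that one of these conditions fails, or that additional symbols provide one of the following:

- a nonempty set with no least element;
- an injection of the universe into some ↓z;
- an injection of ↓x into ↓z, where z<x and x∈C.

An obstruction of cardinality λ=ℵ_α is then well-ordered in type λ, and C is exactly the set of cardinals below λ. So C has order type ω+α, and E is the set of its even positions. The last condition says that α is odd. Conversely, if α is odd, these interpretations and a suitable g give an obstruction. ∎

The same device shows that the successor, limit, regular, singular and strong limit cardinals each form a Π¹₂ class.

## 7. From categories to theories

A presheaf on a small category 𝒜 is *μ-flat* if it is a μ-directed colimit of representables. Equivalently, its category of elements is μ-filtered.

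Regard presheaves as structures with a sort for each object and a unary function for each morphism. Then μ-flatness is expressed by two schemes of μ-geometric axioms.

- Any fewer than μ elements are restrictions of a single element.
- If fewer than μ parallel morphisms f_i give the same restriction of y, then y=z·h for some z and some h for which all hf_i are equal.

Here the choice of morphisms is expressed by a disjunction. The cardinality ‖P‖ of a presheaf is that of the disjoint union of its sorts. Using unary predicates for the sorts and graphs for the functions turns this theory into a one-sorted L_{∞μ}-sentence.

Suppose 𝒦 is κ-accessible and 𝒜 is a skeleton of its κ-presentable objects. Then the functor N(b)=𝒦(−,b)↾𝒜 is an equivalence from 𝒦 to the κ-flat presheaves on 𝒜 [AR, 2.26]. The following comparison of sizes is standard (compare [MP, §2.3] and [LRV1, §4]).

**Lemma 7.1.** In this situation let χ=κ+|Mor 𝒜|, and let λ>χ be κ-good. Then b has size λ if and only if ‖N(b)‖=λ.

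*Proof.* Call a regular cardinal ρ>χ *suitable* if ν^{<κ}<ρ for all ν<ρ. We show that, for suitable ρ, the object b is ρ-presentable exactly when ‖N(b)‖<ρ.

If ‖N(b)‖<ρ, then b is the colimit of its canonical diagram of κ-presentable objects. This diagram has fewer than ρ arrows, so b is ρ-presentable.

Conversely, write b as a κ-directed colimit of objects of 𝒜. The colimits over κ-directed subsets of cardinality <ρ form a ρ-directed system with colimit b. If b is ρ-presentable, it is a retract of one of them. Since N preserves κ-directed colimits, ‖N(b)‖<ρ.

Now λ⁺ is suitable. If λ is regular, λ is suitable as well. If λ is singular, the suitable cardinals (ν^{<κ})⁺, for χ≤ν<λ, are cofinal in λ. The lemma follows. ∎

**Proof of Theorem B(2).** Let T be the theory of κ-flat presheaves on 𝒜. By Theorem 5.3 and Lemma 4.1, χ≤2^{<κ}. So Lemma 7.1 applies to every κ-good λ. If κ^{<κ}=κ, the schemes above have at most κ instances. ∎

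When κ^{<κ}=κ, the results of [E1] therefore identify 𝒦 with the category of κ-points of a κ-separable topos.

**Proof of Theorem B(3).** The theory T has disjunctions of length κ, so we use a smaller category of sorts. Recall that κ is inaccessible. Put ν=|σ|+ℵ₀ and μ=ν⁺<κ. Let 𝒜 now be a skeleton of the objects of 𝒦 of cardinality at most ν. It has fewer than κ morphisms. Put N(b)=𝒦(−,b)↾𝒜.

By Lemma 5.1, b is the μ-directed colimit of its substructures b_i of cardinality at most ν, and N preserves this colimit. So N(b) is μ-flat. Also N is full and faithful, because

Nat(Nb,Nc) = lim_i Nat(Nb_i,Nc) = lim_i 𝒦(b_i,c) = 𝒦(b,c).

Let T′ say of a presheaf M that:

- M is μ-flat;
- there is no natural transformation P→M, for each μ-flat P of cardinality <κ that is not isomorphic to any N(c).

These are sentences of L_{κκ}. We show that the models of T′ are, up to isomorphism, exactly the presheaves N(b).

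Suppose P is μ-flat and maps to N(b). Write P=colim N(D_i) for a μ-directed diagram (D_i,δ_{ij}) in 𝒜. The map to N(b) gives a cocone γ_i : D_i→b. On a cofinal set of indices ℓ(γ_i) has a constant value n. On that set ℓ(δ_{ij})≤2n, by Lemma 4.2(c). By Proposition 5.2 the diagram has a colimit c that N preserves, so P≅N(c). Hence N(b) satisfies T′.

Conversely, let M satisfy T′. Closing subsets under restrictions and witnesses for flatness, in μ steps, shows that M is the κ-directed union of its μ-flat subpresheaves of cardinality <κ. Each of these is isomorphic to some N(c_i). Since N is full and faithful, the c_i form a κ-directed diagram in 𝒦. By Theorem 5.3 it has a colimit c, and M≅N(c).

It remains to compare cardinalities. A path from an object of 𝒜 to b lives on a subset of b of cardinality at most ν. Every point of b lies in the image of such a path. Hence

‖b‖ ≤ ν·‖N(b)‖ and ‖N(b)‖ ≤ (‖b‖+2)^ν.

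For κ-good λ it follows that ‖N(b)‖=λ exactly when ‖b‖=λ. Thus I(λ,T′)=I(λ,𝒦). ∎

**Proof of Corollary C.** Apply Theorem B(3) to the class of Lemma 6.1. Choose a κ-good λ in which T′ is categorical, and let T* be the complete L_{κκ}-theory of its model of cardinality λ.

By strong compactness, any model of T′ of cardinality ≥κ is L_{κκ}-equivalent to one of cardinality ≥λ. By the Löwenheim–Skolem theorem it is then equivalent to one of cardinality λ. So T* and T′ have the same models of cardinality ≥κ, and T* is as required. ∎

## 8. Proof of Theorem D

**(1)⇒(2).** Increase κ until the Π¹₂ class is defined below κ, and apply Theorem B(1).

**(2)⇒(3).** Use the sentence axiomatizing flat presheaves, and Lemma 7.1.

**(3)⇒(1).** Let Ψ be an L_{∞∞}-sentence. If its models have bounded cardinality, its spectrum agrees on good cardinals with the empty class, which is Π¹₂. So assume that Ψ has arbitrarily large models.

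Choose an infinite ρ such that Ψ has at most ρ subformulas, its vocabulary has at most ρ symbols, and its variables are among v_i (i<ρ). Then Ψ has a model in every infinite cardinal λ=λ^ρ.

Let τ consist of:

- two copies of the vocabulary of Ψ, indexed by k=0,1;
- unary functions π_i, for i<ρ;
- unary predicates T^k_χ, for k=0,1 and each subformula χ of Ψ.

An element x codes the assignment v_i↦π_i(x). Tarski's recursive clauses for "χ holds in the k-th copy under the assignment coded by x" form a sentence Θ of L_{∞ω}. For example, the clause for ∃(v_i)_{i∈J}χ is

T^k_{∃(v_i)_{i∈J}χ}(x) ↔ ∃y ( T^k_χ(y) ∧ ⋀_{i∉J} π_i(y)=π_i(x) ).

If every assignment is coded, then Θ forces the predicates T^k_χ to be the true satisfaction predicates.

Add constants c_i (i<ρ) and a unary function f. Let Φ be the disjunction of the following three sentences:

1. ∀x ⋁_{i<ρ} π_i(x)≠c_i;
2. ¬( Θ ∧ ∀x (T⁰_Ψ(x) ∧ T¹_Ψ(x)) );
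3. f is an isomorphism from the first copy onto the second.

A τ-structure is an obstruction for Φ exactly when every assignment is coded, the satisfaction predicates are correct, and the two copies are nonisomorphic models of Ψ.

If λ^ρ=λ, any two nonisomorphic models of Ψ with universe λ can be expanded to such a structure. Hence, for these λ, the sentence Ψ is categorical in λ exactly when there is no obstruction of cardinality λ. This covers all ρ⁺-good cardinals. ∎
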